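\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{mathtools,amssymb,amsthm,mathrsfs,paralist}
\usepackage[T1]{fontenc}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\sS}{\mathscr{S}}
\newcommand{\bk}{\boldsymbol{k}}
\newcommand{\bx}{\boldsymbol{x}}
\newcommand{\bi}{\boldsymbol{i}}
\newcommand{\bj}{\boldsymbol{j}}
\newcommand{\eps}{\epsilon}

\title[Smale horseshoes for SNS]{Smale horseshoes for the 2D Navier--Stokes equation with degenerate stochastic forcing}
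\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Stochastic Navier--Stokes equation; Kolmogorov flow; horseshoes; homoclinic orbits; topological entropy}
\subjclass[2020]{37H05, 37L55, 35Q30, 60H15}

\begin{document}

\begin{abstract}
We consider the 2D Navier--Stokes equation on the torus, without any truncation, driven by white noise on a single Fourier mode. Assume that the coordinates of the wave vector have a common odd divisor greater than one. We prove that, with the forcing fixed, the stochastic flow has a random Smale horseshoe at every sufficiently small viscosity. In particular it has full-horseshoes and positive topological entropy.
\end{abstract}
\maketitle

\section{Introduction}

A fluid stirred by a fixed force is expected to move chaotically once its viscosity is small enough. A standard model for testing this expectation is the 2D Navier--Stokes equation on the torus with white-in-time forcing on a few Fourier modes (SNS for short). Its ergodic theory was developed by E and Mattingly \cite{EM} for the Galerkin truncations (GSNS), and by Hairer and Mattingly \cite{HM} for the equation itself. For GSNS with hypoelliptic forcing and small viscosity the top Lyapunov exponent is positive, by the work of Bedrossian, Blumenthal and Punshon-Smith \cite{BBP,BP}. Huang and Zhang \cite{HZ} asked whether there is also a chaotic structure, such as a Smale horseshoe. They proved that GSNS has full-horseshoes, a weaker structure introduced by Huang and Lu \cite{HL}. In all these results on chaos the admissible viscosities depend on the truncation.

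Results on the untruncated equation are very recent. Lian, Liu, Lu and Zhang \cite{LLLZ} constructed steady forces on long tori for which SNS has a positive Lyapunov exponent and positive metric entropy. At viscosity $\eps$ their force has size $\eps^2$ and their noise has size $O(\eps^{3/2})$; they leave open the limit $\eps\to0$ with fixed noise. Cadiot \cite{Ca} gave a computer-assisted proof of a horseshoe for the deterministic Kolmogorov flow at viscosity $0.038$. For noise on one Fourier shell, non-uniqueness of the stationary measure at small viscosity was obtained by Hairer and Stacy \cite{HS} for truncations, and by Liu, Liu and Shi \cite{LLS} for SNS.

In this paper we find Smale horseshoes in SNS itself, for a fixed forcing and at all small viscosities. We know of no earlier chaotic structure for SNS in this regime.

Let $\mathbb{T}^2=\R^2/2\pi\Z^2$, and let $L^2_0$ be the space of real square-integrable functions on $\mathbb{T}^2$ with mean zero. Fix $\bk\in\Z^2\setminus\{0\}$ and put $\cK=\operatorname{span}\{\cos(\bk\cdot\bx),\sin(\bk\cdot\bx)\}$. The \emph{stochastic Kolmogorov flow} is the vorticity equation
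\begin{equation}\label{SNS}
\partial_tq=\eps\Delta q-\boldsymbol{u}\cdot\nabla q+f+e_1\cos(\bk\cdot\bx)\dot W^1+e_2\sin(\bk\cdot\bx)\dot W^2 .
\end{equation}
Here $\boldsymbol{u}=\nabla^\perp\Delta^{-1}q$ with $\nabla^\perp=(-\partial_2,\partial_1)$, the steady force $f\in\cK$ may be zero, and $e_1e_2\neq0$. The processes $W^1,W^2$ are the coordinates of the two-sided Wiener space $(\Omega,\mathscr{F},\PP)$. We write $\theta^t$ for the Wiener shift and $\theta=\theta^1$. Equation \eqref{SNS} generates a stochastic flow $\Phi^t_\omega\colon L^2_0\to L^2_0$, $t\geq0$. Our main result is the following.

\begin{thm}\label{main}
Assume that the two coordinates of $\bk$ have a common odd divisor $m\geq3$. Then there is $\eps_0>0$ such that for every $\eps\in(0,\eps_0)$ the stochastic flow $\Phi$ of \eqref{SNS} has a random Smale horseshoe. Namely, there are disjoint closed balls $U_1,U_2\subset L^2_0$ and a set $G\in\mathscr{F}$ with $\PP(G)>0$ such that the following holds. Put $J(\omega)=\{j\in\Z:\theta^j\omega\in G\}$. For $\PP$-a.s.\ $\omega$ there is a map $\pi_\omega\colon\{1,2\}^{J(\omega)}\to L^2_0$, depending measurably on $\omega$, such that
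\begin{enumerate}[(a)]
\item $\pi_\omega$ is a homeomorphism onto its image $\Lambda(\omega)$, and $\Phi^1_\omega\circ\pi_\omega=\pi_{\theta\omega}\circ\sigma$, where $(\sigma s)(j)=s(j+1)$;
\item $\Phi^j_\omega(\pi_\omega(s))\in U_{s(j)}$ for every $s$ and every $j\in J(\omega)$ with $j\geq0$;
\item the sets $\Lambda(\omega)$ lie in a fixed closed invariant subspace of $L^2_0$, and within this subspace they are hyperbolic in the sense of Definition \ref{defhyp}.
\end{enumerate}
\end{thm}

\begin{rem}
By the ergodic theorem $J(\omega)\cap\Z_+$ has density $\PP(G)$. Thus (b) says that $\Phi$ has full-horseshoes in the sense of \cite{HL,HZ}. It also shows that the topological entropy of $\Phi^1$ on $\Lambda$ is at least $\PP(G)\log2>0$.
\end{rem}

\begin{rem}\label{weak}
The theorem covers $\bk=(0,n)$ for every positive integer $n$ that is not a power of two. If $f\neq0$, then $\eps_0$ can be taken independent of $e_1,e_2\in[-1,1]\setminus\{0\}$. Hence, at large Reynolds number, arbitrarily weak fluctuations in the amplitude and phase of such a Kolmogorov force produce horseshoes.
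\end{rem}

\begin{rem}
Some condition on $\bk$ is needed. For $|\bk|=1$ all solutions converge to one another at every viscosity, by Marchioro's argument \cite{Ma}. We do not know what happens for the remaining wave vectors.
\end{rem}

We stress what is not proved. The forcing in \eqref{SNS} is not hypoelliptic, and the case of a fixed hypoelliptic forcing remains open. The chaos that we find is topological: we make no claim about the metric entropy of stationary measures, and we have no explicit lower bound for $\PP(G)$.

The horseshoe comes from homoclinic orbits of the laminar solution, which is the Ornstein--Uhlenbeck process in $\cK$. The difficulty is that a combination of energy and enstrophy is monotone. It separates the stable and unstable directions of the linearized equation for every path of the noise, so a homoclinic orbit must use the nonlinearity in an essential way. Our main step shows that the two forced directions, regarded as controls, can switch the nonlinearity off, and then switch it on again for a few chosen triads. This leads to a nonlinear return mechanism that can be computed explicitly.

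Several ideas come from elsewhere. The monotone quantity is classical \cite{Ma}. Large short controls are a basic tool of Agrachev and Sarychev \cite{AS}. Isolating matrix entries by means of a diagonal commutator is familiar from bilinear control, and is used for GSNS in \cite{BP}. Removing an interaction by rapid changes of sign is the dynamical decoupling of quantum control \cite{VKL}. We pass from homoclinic orbits to horseshoes by Palmer's method \cite{Pa}; see \cite{HaL} for semiflows, and \cite{Gu,LW} for random homoclinic orbits in finite dimensions.

The paper is arranged as follows. In Section \ref{sec2} we introduce a class of symmetric vorticities and recall some facts on random dynamical systems. In Section \ref{sec3} we show that the laminar solution is hyperbolic (Proposition \ref{hyp}). In Section \ref{sec4} we construct its homoclinic orbits (Proposition \ref{homoclinic}). In Section \ref{sec5} we build the horseshoe and prove Theorem \ref{main}.

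\section{Symmetric vorticities and random dynamical systems}\label{sec2}

In this section we fix the phase space and collect the standard results that we use. The norm of $L^2$ for the normalized measure is $\|\cdot\|$, and $H^s$ denotes the Sobolev space.

\subsection{The symmetry class}
Write $\bk=m\bk'$. The map $\bx\mapsto(k_2'x_1-k_1'x_2,\ \bk'\cdot\bx)$ is a conformal, orientation-preserving covering of $\mathbb{T}^2$. The pullback by this map is an isometric embedding of $L^2_0$. It takes solutions with wave vector $(0,m)$ and viscosity $\eps|\bk'|^2$ to solutions of \eqref{SNS}. So from now on $\bk=(0,m)$ with $m\geq3$ odd, and $\bx=(x,y)$.

Put $\alpha=\max\{2,m-2\}$ and $\ell=|m-4|$. One checks directly that
\begin{equation}\label{arith}
2\alpha>m,\qquad \alpha^2+4<m^2,\qquad \ell\text{ is odd},\qquad \ell<\alpha,\qquad \alpha^2+n^2\neq m^2\text{ for odd }n.
\end{equation}
Let
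\[
\cH=\{v\in L^2_0:\ v(x+2\pi/\alpha,y)=v(x,y),\ \ v(-x,y+\pi)=-v(x,y)\}.
\]
Both conditions express symmetries of the unforced equation, and $\cK\subset\cH$ because $m$ is odd. Hence $\cH$ is invariant under $\Phi$. Its elements are the series $v=\sum v_{r,n}e^{i(\alpha rx+ny)}$ with
\begin{equation}\label{sym}
v_{-r,-n}=\overline{v_{r,n}},\qquad v_{r,-n}=(-1)^{n+1}\overline{v_{r,n}}.
\end{equation}
For $r,n\geq0$, the \emph{block} $\cH_{r,n}$ consists of the $v\in\cH$ with frequencies $(\pm\alpha r,\pm n)$. The $r$th \emph{row} is $\cH_r=\bigoplus_n\cH_{r,n}$. The row $\cH_0$ is called \emph{zonal}; it contains only odd frequencies. For $r\geq1$, the coordinate $v_{r,n}$ identifies $\cH_{r,n}$ with $\C$ if $n\geq1$, and with $i\R$ if $n=0$. Set
\[
\kappa_{r,n}=\alpha^2r^2+n^2,\qquad d_{r,n}=1-\frac{m^2}{\kappa_{r,n}},\qquad D=1+m^2\Delta^{-1},\qquad Q(v)=\langle Dv,v\rangle .
\]
The operator $D$ acts on $\cH_{r,n}$ as $d_{r,n}$. By \eqref{arith}, $Q$ is equivalent to $\|\cdot\|^2$ on $\bigoplus_{r\geq2}\cH_r$. Let
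\[
E=\bigoplus_{n:\ d_{1,n}<0}\cH_{1,n},
\]
and let $\Pi$ be the orthogonal projection onto $E$. The space $E$ is finite-dimensional and contains $\cH_{1,2}$.

\subsection{The cocycle around the laminar solution}
Let $B$ be the symmetric bilinear map with $B(v,v)=-\nabla^\perp\Delta^{-1}v\cdot\nabla v$. In terms of the Fourier coefficients $\hat v_{\bj}$,
\begin{equation}\label{B}
B(v,v)=\frac12\sum_{\bi,\bj}(i_1j_2-i_2j_1)\Big(\frac1{|\bj|^2}-\frac1{|\bi|^2}\Big)\hat v_{\bi}\hat v_{\bj}\,e^{i(\bi+\bj)\cdot\bx}.
\end{equation}
An element $\zeta\in\cK$ has velocity $(U_\zeta(y),0)$ with $U_\zeta''=-m^2U_\zeta$, and $B(\zeta,\zeta)=0$. Put $L_\zeta v=2B(\zeta,v)$. Then
\begin{equation}\label{L}
L_\zeta v=-U_\zeta\,\partial_xDv,\qquad
(L_\zeta v)_{r,n}=r\big(b\,d_{r,n-m}v_{r,n-m}-\bar b\,d_{r,n+m}v_{r,n+m}\big),
\end{equation}
where $b=\alpha\zeta_{0,m}/m$ runs over $\C$ as $\zeta$ runs over $\cK$. In particular $L_\zeta$ preserves each row, is bounded on it, and vanishes on $\cH_0$.

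The \emph{laminar solution} $Z_t(\omega)=Z_0(\theta^t\omega)\in\cK$ is the stationary solution of
\[
dZ=(f-\eps m^2Z)\,dt+e_1\cos(my)\,dW^1+e_2\sin(my)\,dW^2 .
\]
The path $Z$ determines $\omega$. The difference $v=q-Z$ solves
\begin{equation}\label{control}
\partial_tv=\eps\Delta v+L_{\zeta(t)}v+B(v,v)
\end{equation}
with $\zeta=Z$. For any $T>0$ and $\zeta\in L^4([0,T];\cK)$, let $S_\zeta\colon\cH\to\cH$ be the time-$T$ map of \eqref{control}. We write $S^0_t$ for the time-$t$ map with $\zeta=0$. Setting $F_\omega=S_{Z(\omega)|_{[0,1]}}$, we have
\begin{equation}\label{conj}
\Phi^1_\omega(Z_0(\omega)+v)=Z_0(\theta\omega)+F_\omega(v).
\end{equation}

We recall the usual estimates
\begin{equation}\label{est}
\|B(v,w)\|_{H^{-3/2}}\leq C\|v\|\|w\|,\qquad \langle B(v,v),v\rangle=0,\qquad
\|e^{t\eps\Delta}\|_{H^{-3/2}\to L^2}\leq C(\eps t)^{-3/4},
\end{equation}
together with $\|L_\zeta v\|_{H^{-1}}\leq C\|\zeta\|\|v\|$ and $\langle L_\zeta v,v\rangle\leq C\|\zeta\|\|v\|^2$. By the theory of semilinear parabolic equations \cite{He}, the map $(\zeta,v)\mapsto S_\zeta(v)$ is smooth on $L^4([0,T];\cK)\times\cH$, and $\mathrm{d}S_\zeta(v)$ is compact. Gronwall's inequality gives
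\[
\log^+\sup_{\|v\|\leq R}\big(\|\mathrm{d}F_\omega(v)\|+\|\mathrm{d}^2F_\omega(v)\|\big)\leq C_R\exp\Big(C\sup_{0\leq t\leq1}\|Z_t\|\Big),
\]
and the right side is integrable since $Z$ is Gaussian. By backward uniqueness \cite{BT}, $F_\omega$ and $\mathrm{d}F_\omega(v)$ are injective. Thus $F$ is a regular cocycle in the following sense.

\subsection{Hyperbolic random fixed points}

\begin{definition}
A \emph{regular cocycle} is a measurable family of injective $C^2$ maps $F_\omega$ of a separable Hilbert space $\cH$ with the following properties: $F_\omega(0)=0$; every $\mathrm{d}F_\omega(v)$ is compact and injective; and $\log^+\sup_{\|v\|\leq R}(\|\mathrm{d}F_\omega(v)\|+\|\mathrm{d}^2F_\omega(v)\|)$ is integrable for every $R$. An \emph{orbit} over $\omega$ is a sequence with $v_{n+1}=F_{\theta^n\omega}(v_n)$. Its \emph{variational equation} is $\xi_{n+1}=\mathrm{d}F_{\theta^n\omega}(v_n)\xi_n$.
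\end{definition}

The multiplicative ergodic theorem \cite{Ru,LL}, applied to $\mathrm{d}F_\omega(0)$, gives almost surely an invariant splitting $\cH=E^u(\omega)\oplus E^s(\omega)$. Vectors in $E^s$ decay exponentially. The space $E^u$ is the sum of the Oseledets spaces with nonnegative exponents. It is finite-dimensional, and each of its vectors has a backward orbit under the linear cocycle that grows at most subexponentially. The fixed point $0$ is called \emph{hyperbolic} if no exponent vanishes. In this case one has Lyapunov norms and local invariant manifolds \cite{Ru,LL,LY}, which we use in the following form.

\begin{proposition}\label{pesin}
Let $0$ be a hyperbolic fixed point of a regular cocycle. There are constants $\lambda,C_0>0$, a random variable $K$ with $K(\theta^{\pm1}\omega)\leq e^{\lambda/10}K(\omega)$, and a measurable family of norms $|\cdot|_\omega$, such that almost surely the following holds.
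\begin{enumerate}[(i)]
\item $\|v\|\leq|v|_\omega\leq K(\omega)\|v\|$, and $|v|_\omega=\max\{|v^u|_\omega,|v^s|_\omega\}$.
\item From $|\cdot|_\omega$ to $|\cdot|_{\theta\omega}$, the map $\mathrm{d}F_\omega(0)$ has norm at most $C_0$, and it expands $E^u$ and contracts $E^s$ by a factor at least $e^\lambda$. Moreover $\mathrm{d}^2F_\omega(v)$ has norm at most $1$ when $|v|_\omega\leq1$.
\item There is a $C^1$ submanifold $W^u(\omega)\ni0$, tangent to $E^u(\omega)$, with this property. Every $v_0\in W^u(\omega)$ has a backward orbit with $\|v_n\|=O(e^{-\lambda|n|/2})$, and every bounded solution $(\xi_n)_{n\leq0}$ of its variational equation has $\xi_0\in T_{v_0}W^u(\omega)$.
\item There is a $C^1$ submanifold $W^s(\omega)\ni0$, tangent to $E^s(\omega)$, with this property. The forward orbit of every $v_0\in W^s(\omega)$ satisfies $\|v_n\|=O(e^{-\lambda n/2})$, and every bounded solution $(\xi_n)_{n\geq0}$ of its variational equation has $\xi_0\in T_{v_0}W^s(\omega)$.
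\end{enumerate}
\end{proposition}

The statements about tangent spaces are the usual consequence of invariant cones. Indeed, a sequence that is bounded in $\cH$ grows at most like $e^{\lambda|n|/10}$ in the norms $|\cdot|_{\theta^n\omega}$.

Let $X_\omega$ be the Banach space of sequences $\xi\in\cH^{\Z}$ with $|\xi|_\omega:=\sup_n|\xi_n|_{\theta^n\omega}<\infty$. For $v\in X_\omega$ put
\[
\mathcal{F}_\omega(v)_n=v_n-F_{\theta^{n-1}\omega}(v_{n-1}),\qquad
(\mathcal{T}_\omega(v)\xi)_n=\xi_n-\mathrm{d}F_{\theta^{n-1}\omega}(v_{n-1})\xi_{n-1}.
\]

\begin{definition}\label{defhyp}
A nonzero orbit $(v_n)_{n\in\Z}$ is a \emph{nondegenerate homoclinic orbit} if $\|v_n\|=O(e^{-\lambda|n|/2})$ and its variational equation has no nonzero bounded solution on $\Z$. An invariant family of sets is \emph{hyperbolic} if $\mathcal{T}_\omega(v)$ is invertible on $X_\omega$ for all orbits $v$ in the family, with uniformly bounded inverse. For $\Phi$ this is understood through \eqref{conj}.
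\end{definition}

The last condition is the standard characterization of an exponential dichotomy; see \cite[Section 7.6]{He}.

\section{Hyperbolicity of the laminar solution}\label{sec3}

In this section we study the linearization of \eqref{control} at zero,
\begin{equation}\label{lin}
\partial_tv=\eps\Delta v+L_{\zeta(t)}v .
\end{equation}
For constant $\zeta$ its instability goes back to Meshalkin and Sinai \cite{MS}. We need more than instability: we must exclude zero exponents and locate $E^u$ and $E^s$.

\subsection{An indefinite quadratic form}
By \eqref{L} we have $\langle L_\zeta v,Dv\rangle=0$, so $e^{tL_\zeta}$ preserves $Q$. Since $\Delta v=\Delta Dv-m^2v$, every solution of \eqref{lin} satisfies
\begin{equation}\label{Qid}
\frac{d}{dt}Q(v)=-2\eps m^2Q(v)-2\eps\|\nabla Dv\|^2 .
\end{equation}
Hence the cone $\{Q<0\}$ is forward invariant, and inside it
\begin{equation}\label{logQ}
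\frac{d}{dt}\log|Q(v)|=2\eps\big(g(v)-m^2\big),\qquad g(v):=\frac{\|\nabla Dv\|^2}{|Q(v)|}.
\end{equation}
We will show that $g$ is large on average. The reason is a convexity property of the inviscid problem, which is related to the nonpositive curvature along flows with constant pressure \cite{Mi}.

\begin{lemma}\label{convex}
Let $U=U_\zeta$ with $0\neq\zeta\in\cK$. Suppose that $w\in L^2_{\rm loc}(\R;\cH_1\cap H^1)$ solves $\partial_tw=-D(U\partial_xw)$, and that $\sup_{T\geq1}\frac1{2T}\int_{-T}^T\|\nabla w\|^2dt<\infty$. Then $w=0$.
\end{lemma}

\begin{proof}
The equation is a linear ordinary differential equation in $\cH_1\cap H^1$, so $w$ is smooth in $t$ with values in this space. Put $\cD=\partial_t+U\partial_x$. The equation gives $\Delta\cD w=-m^2U\partial_xw=U''\partial_xw$. Expanding the left side, we get $\cD\Delta w+2U'\partial_x\partial_yw=0$. Therefore, in the sense of distributions,
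\[
\operatorname{div}(\cD^2\nabla w)=\cD\big(\cD\Delta w+2U'\partial_x\partial_yw\big)=0 .
\]
The operator $U\partial_x$ is skew, and it is bounded on functions with $x$-frequencies $\pm\alpha$. It follows that
\[
\frac{d^2}{dt^2}\|\nabla w\|^2=2\|\cD\nabla w\|^2+2\langle\cD^2\nabla w,\nabla w\rangle=2\|\cD\nabla w\|^2 .
\]
A nonnegative convex function on $\R$ with bounded symmetric means is constant. So $\cD\nabla w=0$. The first component gives $\cD w=0$. Then $U'\partial_xw=\partial_y\cD w-\cD\partial_yw=0$, and hence $w=0$.
\end{proof}

\begin{lemma}\label{average}
For every $A>0$ there is $\delta>0$ with the following property. Let $0<\eps\leq\delta$, and let $\zeta\colon[0,1/\delta]\to\cK$ be continuous and stay within distance $\delta$ of a fixed unit vector. Then every solution of \eqref{lin} in $\cH_1$ with $Q(v(0))<0$ satisfies $\delta\int_0^{1/\delta}g(v(t))\,dt\geq A$.
\end{lemma}

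\begin{proof}
Otherwise there are counterexamples $(\eps_j,\zeta_j,v_j)$ with $\delta_j\to0$. By the Hardy--Littlewood maximal inequality, there is a point in the middle third of $[0,1/\delta_j]$ at which all centered means of $g(v_j)$ are at most $10A$. Move this point to $t=0$, and normalize $Q(v_j(0))=-1$. By \eqref{logQ}, $Q(v_j(t))\to-1$ locally uniformly on $\R$.

Thus $w_j=Dv_j$ is bounded in $L^2_{\rm loc}(\R;H^1)$. It solves $\partial_tw_j=\eps_j\Delta w_j-D(U_{\zeta_j}\partial_xw_j)$, so $\partial_tw_j$ is bounded in $L^2_{\rm loc}(\R;H^{-1})$. Pass to a subsequence along which $\zeta_j$ converges uniformly to a unit vector, and along which $w_j\to w$ in $L^2_{\rm loc}(\R;L^2)$ by the Aubin--Lions lemma. The limit $w$ satisfies the hypotheses of Lemma \ref{convex}, so $w=0$. But the nonzero numbers $d_{1,n}$ are bounded away from zero, so $|Q(v_j)|\leq C\|w_j\|^2$. This is a contradiction.
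\end{proof}

\subsection{The stable and unstable spaces}

\begin{proposition}\label{hyp}
There is $\eps_0>0$ such that for all $\eps\in(0,\eps_0)$ the fixed point $0$ of $F$ is hyperbolic. Moreover, almost surely $\Pi\colon E^u(\omega)\to E$ is an isomorphism and $\cH=E\oplus E^s(\omega)$.
\end{proposition}

\begin{proof}
Take $\delta$ from Lemma \ref{average} with $A=8m^2$. Call $n\in\Z$ \emph{good} if
\[
\|Z_n\|\geq\eps^{-1/4}\qquad\text{and}\qquad\sup_{0\leq t\leq1}\|Z_{n+t}-Z_n\|\leq\delta\|Z_n\|.
\]
The vector $Z_0$ is Gaussian. Its mean is $f/(\eps m^2)$, and its covariance is $\eps^{-1}$ times a fixed nondegenerate matrix. The supremum above is bounded in probability as $\eps\to0$. So for small $\eps$ an integer is good with probability at least $1/2$. If $f\neq0$, this is uniform in $|e_1|,|e_2|\leq1$. No smallness of $\eps$ is used outside the present proof, which justifies Remark \ref{weak}.

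Let $n$ be good, and rescale time on $[n,n+1]$ by the factor $\|Z_n\|$. For small $\eps$ the new viscosity is at most $\delta$, and the new interval has length at least $2/\delta$. We can cover half of it by disjoint intervals of length $1/\delta$ and apply Lemma \ref{average} to each. This gives $\int_n^{n+1}g(v)\,dt\geq4m^2$ for every solution of \eqref{lin} in $\cH_1\cap\{Q<0\}$. Now use \eqref{logQ}, the ergodic theorem and the bound $|Q(v)|\leq C\|v\|^2$. We obtain, almost surely,
\begin{equation}\label{growth}
\liminf_{n\to\infty}\frac1n\log\|v(n)\|\geq\eps m^2\qquad\text{whenever }v(0)\in\cH_1,\ Q(v(0))<0 .
\end{equation}

Let $0\neq v(0)\in E^u(\omega)$, and let $v(t)$, $t\leq0$, be its backward orbit, which grows at most subexponentially along the integers. Equation \eqref{lin} preserves the rows. It contracts $\cH_0$ exponentially, and by \eqref{Qid} it also contracts $\bigoplus_{r\geq2}\cH_r$ exponentially. Hence $v(t)\in\cH_1$. Integrating \eqref{Qid} from $-\infty$ gives
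\[
Q(v(0))=-2\eps\int_{-\infty}^0e^{2\eps m^2t}\|\nabla Dv(t)\|^2\,dt .
\]
If this vanished, we would have $Dv=0$ and $v(t)=e^{-\eps m^2t}v(0)$, which grows exponentially as $t\to-\infty$. So $Q(v(0))<0$. By \eqref{growth}, no exponent is zero.

Since $Q\geq0$ on $\cH_1\cap\ker\Pi$, the projection $\Pi$ is injective on $E^u$. Since $Q<0$ on $E\setminus\{0\}$, \eqref{growth} gives $E\cap E^s=\{0\}$. Therefore $\dim E\leq\operatorname{codim}E^s=\dim E^u\leq\dim E$, and the last two claims follow.
\end{proof}

\section{Homoclinic orbits of the laminar solution}\label{sec4}

In this section $\eps>0$ is fixed, and we regard $\zeta$ in \eqref{control} as a control. We first describe some maps that can be approximated by the maps $S_\zeta$. We then combine them to send a piece of the unstable manifold across the stable manifold.

\subsection{Preparatory lemmas}
Give $C^1(\cH,\cH)$ the topology of uniform convergence of $(v,\xi)\mapsto(\Theta(v),\mathrm{d}\Theta(v)\xi)$ on compact subsets of $\cH\times\cH$. Let $\sS$ be the closure of the set of all $S_\zeta$, with $T>0$ arbitrary. Composition is separately continuous, so $\sS$ is a semigroup. A strong limit of a sequence of linear elements of $\sS$ belongs to $\sS$. By the Lie product formulas for sums and commutators, the bounded operators $X$ with $e^{tX}\in\sS$ for all $t\in\R$ form a Lie algebra.

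\begin{lemma}\label{impulse}
For every $\zeta\in\cK$ we have $e^{L_\zeta}\in\sS$.
\end{lemma}

\begin{proof}
Use the constant control $\zeta/\tau$ on $[0,\tau]$. After rescaling time, we get the time-one map of $\partial_tv=(L_\zeta+\tau\eps\Delta)v+\tau B(v,v)$. Let $P^\tau_t$ be the semigroup of the linear part. For each $s\in\R$ one has $\langle L_\zeta v,v\rangle_{H^s}\leq C_s\|v\|_{H^s}^2$. Energy estimates therefore give $\|P^\tau_t\|_{H^{-3/2}\to L^2}\leq C(\tau t)^{-3/4}$ for $t\leq1$. They also show that $P^\tau_1\to e^{L_\zeta}$ strongly as $\tau\to0$. By Duhamel's formula and \eqref{est}, the time-one map is $P^\tau_1+O(\tau^{1/4})$ in $C^1$ on bounded sets.
\end{proof}

By \eqref{L}, the operator $L_\zeta$ is a sum of couplings between the indices $(r,n)$ and $(r,n+m)$. We show that these couplings can be used one at a time. For $r\geq1$ and $p\in\Z+\frac12$, the \emph{edge} $(r,p)$ joins $(r,p-\frac m2)$ to $(r,p+\frac m2)$. Let $\varphi$ be a bounded real function on edges that is even in $p$. For $b\in\C$ define
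\[
(X^b[\varphi]v)_{r,n}=r\Big(b\,\varphi(r,n-\tfrac m2)\,d_{r,n-m}v_{r,n-m}-\bar b\,\varphi(r,n+\tfrac m2)\,d_{r,n+m}v_{r,n+m}\Big),
\]
and let $X^b[\varphi]=0$ on $\cH_0$. This operator respects \eqref{sym}, and the operators $X^b[1]$ are exactly the $L_\zeta$. Let $\delta_{r,p}$ be the indicator function of $\{(r,p),(r,-p)\}$.

\begin{lemma}\label{edge}
Let $r\geq1$ and $n\in\Z$, and assume that $d_{r,n+jm}\neq0$ for all $j\geq1$. Then $\exp X^b[\delta_{r,n+m/2}]\in\sS$ for every $b\in\C$.
\end{lemma}

\begin{proof}
Fix $N\geq r$, and consider only the rows $1,\dots,N$. There the $X^b[\varphi]$ are bounded operators on the complex space of square-summable sequences. Let $\mathfrak{g}$ be the norm-closed real Lie algebra generated by the $X^b[1]$. Let $\mathcal{A}$ be the space of those $\varphi$ for which $X^b[\varphi]\in\mathfrak{g}$ for all $b$. This space is closed under uniform limits and contains $1$.

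Write $X^b[\varphi]=bP_\varphi-\bar bM_\varphi$, and put
\[
a(r,p)=r^2d_{r,p-m/2}\,d_{r,p+m/2},\qquad
(\mathcal{C}\chi)(r,p)=2\chi(r,p)-\chi(r,p+m)-\chi(r,p-m).
\]
Let $Y[\chi]$ be the diagonal operator with entries $\chi(r,n-\frac m2)-\chi(r,n+\frac m2)$. Direct multiplication gives
\[
[P_\varphi,M_\psi]=Y[a\varphi\psi],\qquad [Y[\chi],P_\psi]=P_{\psi\,\mathcal{C}\chi},\qquad [Y[\chi],M_\psi]=-M_{\psi\,\mathcal{C}\chi}.
\]
Consequently
\[
[X^1[\varphi],X^i[1]]+[X^1[1],X^i[\varphi]]=4iY[a\varphi],\qquad
[iY[\chi],X^b[\psi]]=X^{ib}[\psi\,\mathcal{C}\chi],
\]
and we conclude that
\begin{equation}\label{rule}
\varphi,\psi\in\mathcal{A}\quad\Longrightarrow\quad\psi\cdot\mathcal{C}(a\varphi)\in\mathcal{A}.
\end{equation}

In particular $\mathcal{A}$ contains all polynomials in $\mu=\mathcal{C}a$. On each row, $a$ is an even rational function of $p$, and as $|p|\to\infty$
\[
a(r,p)=r^2\big(1-2m^2p^{-2}+O(p^{-4})\big),\qquad \mu(r,p)=12m^4r^2p^{-4}+O(p^{-6}).
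\]
So the nonzero values of $\mu$ are isolated. By the Weierstrass theorem, $\mathcal{A}$ contains the indicator of each nonzero level set of $\mu$.

Choose $p_0>m$ such that on each row, for $|p|\geq p_0$, the function $\mu$ is positive and strictly decreasing in $|p|$, and $|a-r^2|<1$. Let $I$ be the level set of $\mu$ through $(r,p)$. If $p$ is large enough, then $I$ avoids the finitely many edges whose second coordinate lies in $(-p_0,p_0)$. Hence $I$ meets each row in at most one pair $(r',\pm p')$, and no two of its edges are adjacent. It follows that $1_I\cdot\mathcal{C}(a1_I)=2a1_I$, and \eqref{rule} gives $a^j1_I\in\mathcal{A}$ for all $j\geq0$. On $I$ the function $a$ separates the rows. Therefore $\delta_{r,p}\in\mathcal{A}$ for all large $p$. Finally,
\[
\mathcal{C}(a\delta_{r,p})=a(r,p)\big(2\delta_{r,p}-\delta_{r,p+m}-\delta_{r,p-m}\big).
\]
By \eqref{rule} and the hypothesis, downward induction in steps of $m$ gives $\delta_{r,n+m/2}\in\mathcal{A}$.

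By the Lie product formulas, there is a finite product $g_N$ of operators $e^{L_\zeta}$ that is within $1/N$ of $\exp X^b[\delta_{r,n+m/2}]$ in norm on the rows $1,\dots,N$. This product is the identity on $\cH_0$. On the rows beyond $N$ it preserves $Q$, so its norm there is bounded independently of $N$. Thus $g_N\to\exp X^b[\delta_{r,n+m/2}]$ strongly, and Lemma \ref{impulse} completes the proof.
\end{proof}

Call a block $\cH_{r,n}$ \emph{reversible} if $r\geq2$, or if $r=1$, $n\geq1$ and $d_{1,n}\neq0$. By \eqref{arith}, every block with $r\geq1$ and $n$ odd is reversible. In the first row we abbreviate $v_n=v_{1,n}$, $d_n=d_{1,n}$, $\kappa_n=\kappa_{1,n}$, and we put $\tilde v_n=|d_n|^{1/2}v_n$. This notation is used until the end of Section \ref{secfold}.

\begin{lemma}\label{elements}
The semigroup $\sS$ contains the following linear maps, each of which is the identity on all blocks that are not mentioned:
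\begin{enumerate}[(i)]
\item multiplication of one reversible block by $-1$;
\item for $\cH_{1,n}\subset E$ and $\beta\geq0$, a map of $\cH_{1,n}\oplus\cH_{1,n+m}$ with norm $O(e^\beta)$, whose entry from $\cH_{1,n}$ to $\cH_{1,n}$ is $\cosh\beta$;
\item for $\beta\geq0$ and $n\in\{2-2m\}\cup\{2+jm:j\geq1\}$, the \emph{boost}
\[
A_{n,\beta}\colon(\tilde v_2,\tilde v_n)\mapsto(\tilde v_2\cosh\beta+\tilde v_n\sinh\beta,\ \tilde v_2\sinh\beta+\tilde v_n\cosh\beta).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $n\geq1$ or $n\equiv2\pmod m$, and let $n'=n+m$. After rescaling $b$, the operator $X^b[\delta_{r,n+m/2}]$ generates the system
\begin{equation}\label{link}
\dot v_{r,n'}=b\,d_{r,n}v_{r,n},\qquad \dot v_{r,n}=-\bar b\,d_{r,n'}v_{r,n'} .
\end{equation}
For $n=0$ and $b=1/r$, it generates by \eqref{sym} the system
\begin{equation}\label{link0}
\operatorname{Im}\dot v_{r,m}=d_{r,0}\operatorname{Im}v_{r,0},\qquad
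\operatorname{Im}\dot v_{r,0}=-2d_{r,m}\operatorname{Im}v_{r,m}.
\end{equation}
Up to a rescaling of the coordinates, these flows are rotations if the two numbers $d$ have the same sign, and hyperbolic rotations if they have opposite signs. Lemma \ref{edge} applies whenever $n\geq0$. This proves (ii).

Let $\cH_{r,n}$ be reversible with $n\geq1$. The commutator of the fields \eqref{link} with $b=1$ and $b=i$ is a nonzero real multiple of $\operatorname{diag}(i,-i)$. So we can change the signs of $\cH_{r,n}$ and $\cH_{r,n+m}$ together. A product of such maps changes the signs of $\cH_{r,n}$ and $\cH_{r,n+jm}$. Letting $j\to\infty$ gives (i). Now let $n=0$ and $r\geq2$. Then \eqref{link0} provides the rotation by $\pi$ of the plane spanned by $\cH_{r,0}$ and a line in $\cH_{r,m}$. Conjugation by quarter turns of \eqref{link} moves this line into $\cH_{r,jm}$. All these maps preserve $Q$, so they are uniformly bounded, and we let $j\to\infty$ again.

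For (iii), \eqref{arith} shows that $d_n\neq0$ for all $n\equiv2\pmod m$ with $n\geq2-m$. So Lemma \ref{edge} gives \eqref{link} for all consecutive terms of the progression $2-2m,\,2-m,\,2,\,2+m,\dots$. The commutator of the fields \eqref{link} for $(n,n')$ and $(n',n'')$, with parameters $b$ and $b'$, is the field \eqref{link} for $(n,n'')$ with parameter $\pm d_{n'}bb'$. Hence \eqref{link} is available for any two terms of the progression. For the pair $(2,n)$ we have $d_2<0<d_n$, and a suitable real $b$ gives $A_{n,\beta}$.
\end{proof}

Each term of \eqref{B} involves a \emph{triad} of frequencies $\bi,\bj,\bi+\bj$. Let $m<n<n'$ with $n'-n=\ell$. Let $B_{n,n'}$ be the sum of the terms whose triad has one frequency in $\cH_{1,n}$, one in $\cH_{1,n'}$, and one in $\cH_0$. Put
\[
z=v_{0,\ell},\qquad z_+=v_{0,n+n'},\qquad h_n=1-\ell^2/\kappa_n>0 .
\]
By \eqref{sym} and \eqref{B}, the equation $\dot v=B_{n,n'}(v,v)$ reads
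\begin{equation}\label{triad}
\begin{aligned}
\dot v_{n'}&=\tfrac\alpha\ell\,h_n\,z\,v_n+c_1z_+\bar v_n, &\qquad
\dot z&=2\alpha\ell\big(\kappa_n^{-1}-\kappa_{n'}^{-1}\big)\,v_{n'}\bar v_n,\\
\dot v_n&=-\tfrac\alpha\ell\,h_{n'}\,\bar z\,v_{n'}+c_2z_+\bar v_{n'}, &
\dot z_+&=c_3\,v_nv_{n'},
\end{aligned}
\end{equation}
with all other blocks constant. The values of $c_1,c_2,c_3$ will play no role. The next lemma is the key to the construction.

\begin{lemma}\label{decouple}
For every $t>0$, the semigroup $\sS$ contains $e^{t\eps\Delta}$. It also contains the time-$t$ map of $\partial_tv=\eps\Delta v+B_{n,n'}(v,v)$.
\end{lemma}

\begin{proof}
Let $\mathbb{G}$ be the compact group of the isometries $g$ that multiply each reversible block $\cH_{r,n}$ by a sign $g_{r,n}$ and fix the other blocks. By Lemma \ref{elements}(i), $\mathbb{G}\subset\sS$. Put $B^g(v,w)=gB(gv,gw)$. The flow of $\partial_tv=\eps\Delta v+B^g(v,v)$ is $gS^0_tg\in\sS$. For a continuous probability density $\varrho$ with respect to Haar measure, let $B_\varrho=\int B^g\varrho(g)\,dg$. All these bilinear maps satisfy \eqref{est} with the same constant.

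We claim that the flow of $\partial_tv=\eps\Delta v+B_\varrho(v,v)$ lies in $\sS$. Choose a sequence $g_1,g_2,\dots$ equidistributed for $\varrho\,dg$. Let $b_N(t)$ run periodically through $B^{g_1},\dots,B^{g_N}$, spending time $N^{-2}$ at each. For fixed $v,w$, the map $g\mapsto B^g(v,w)\in H^{-3/2}$ is continuous. Hence, locally uniformly in $t$,
\begin{equation}\label{weakconv}
\int_0^t\big(b_N(s)-B_\varrho\big)(v,w)\,ds\to0\quad\text{in }H^{-3/2}.
\end{equation}
The solution maps of $\partial_tv=\eps\Delta v+b_N(t)(v,v)$ lie in $\sS$. Let $v^N$ be solutions of these equations, and let $v$ solve the averaged equation, with $v^N(0)\to v(0)$. Then $\|v^N(t)\|\leq\|v^N(0)\|$, and
\begin{align*}
(v^N-v)(t)={}&e^{t\eps\Delta}(v^N-v)(0)+\int_0^te^{(t-s)\eps\Delta}\,b_N(s)(v^N+v,v^N-v)\,ds\\
&+\int_0^te^{(t-s)\eps\Delta}\big(b_N(s)-B_\varrho\big)(v,v)\,ds .
\end{align*}
In the last integral, the part $s>t-\eta$ is $O(\eta^{1/4})$ by \eqref{est}. On the remaining part, we approximate $e^{(t-s)\eps\Delta}$ and $v(s)$ in norm by step functions and apply \eqref{weakconv}. So the last integral tends to zero, locally uniformly in $t$. The singular Gronwall inequality gives $v^N(t)\to v(t)$. The same argument applies to the linearized equations, and the claim follows.

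It remains to compute $B_\varrho$. In $B^g$, each term of \eqref{B} is multiplied by a character of $\mathbb{G}$, namely the product of the signs of the three blocks of its triad. There are three cases.
\begin{itemize}
\item If all three frequencies are zonal, the term vanishes.
\item If none is zonal, one of the three row numbers is the sum of the other two. The corresponding block has $r\geq2$ and occurs only once. So the character depends on a sign with $r\geq2$.
\item Otherwise exactly one frequency is zonal. We may assume that it is odd, since $v$ and $B^g(v,v)$ lie in $\cH$. The other two blocks are then $\cH_{r,j}$ and $\cH_{r,j'}$ with $j-j'$ odd. They are distinct, and at least one is reversible.
\end{itemize}
Thus the trivial character never occurs, and $\varrho=1$ gives $B_\varrho=0$. The character $g_{1,n}g_{1,n'}$ occurs exactly for the terms of $B_{n,n'}$. So $\varrho=1+g_{1,n}g_{1,n'}$ gives $B_\varrho=B_{n,n'}$.
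\end{proof}

A map $R\colon E\to E$ is called a \emph{dilation} if it multiplies each block $\cH_{1,n}\subset E$ by a number $R_n>0$.

\begin{lemma}\label{dilation}
For every dilation $R$ we have $R\Pi\in\sS$.
\end{lemma}

\begin{proof}
For large $t$, let $g_t$ be the product of the maps in Lemma \ref{elements}(ii) over all blocks of $E$, with parameters given by $\cosh\beta_n=R_ne^{2\eps\kappa_nt}$. These maps act on disjoint pairs of blocks. The entry of $e^{t\eps\Delta}g_te^{t\eps\Delta}\in\sS$ from $\cH_{1,n}$ to itself is $R_n$. Its other entries on $\cH_{1,n}\oplus\cH_{1,n+m}$ are $O(e^{-\eps(\kappa_{n+m}-\kappa_n)t})$. On the remaining blocks it equals $e^{2t\eps\Delta}$. So it converges in norm to $R\Pi$.
\end{proof}

\subsection{Folding the unstable modes}\label{secfold}
The idea is to use the mode $v_2$ to create a strong zonal flow $z$. This flow carries a copy of $v_2$ to a higher frequency. The transport preserves $\sum h_n|v_n|^2$, and for that reason it increases $\sum d_n|v_n|^2$. A final boost then allows the copy to cancel the original.

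\begin{proposition}\label{fold}
There are a smooth map $\Gamma\colon E\to E$ with $\Gamma\circ\Pi\in\sS$ and a point $\xi_*\in E\setminus\{0\}$ such that $\Gamma(\xi_*)=0$ and $\mathrm{d}\Gamma(\xi_*)$ is invertible.
\end{proposition}

\begin{proof}
Put $n_j=m+2+j\ell$ for $0\leq j\leq m$. Then $n_0\equiv n_m\equiv2\pmod m$. Let $V\supset E$ be the sum of the blocks $\cH_{0,n}$ and $\cH_{1,n}$ with $n\leq2n_m$. All the maps used below preserve this finite-dimensional space.

\textbf{Step 1:} We remove the viscosity from the triad flows. Let $\Psi^{n,n'}_t$ be the flow of \eqref{triad} on $V$. It is complete, because it preserves the norm. Let $\Theta\colon V\to V$ be a finite composition of boosts, maps $e^{t\eps\Delta}$, and maps $\Psi^{n,n'}_t$, with $t>0$. We claim that
\begin{equation}\label{words}
R\Pi\circ\Theta\circ\Pi\in\sS\qquad\text{for every dilation }R.
\end{equation}
To see this, replace each $\Psi^{n,n'}_t$ in $\Theta$ by the time-$t/N$ map of $\partial_tv=\eps\Delta v+B_{n,n'}(v,v)$. By Lemmas \ref{elements} and \ref{decouple}, this gives a map $\Theta_N\in\sS$. Conjugation by $v\mapsto Nv$ leaves the linear factors unchanged. It turns each nonlinear factor into the time-$t$ map of $\partial_tv=N^{-1}\eps\Delta v+B_{n,n'}(v,v)$. Hence $N^{-1}\Theta_N(N\,\cdot)\to\Theta$ in $C^1_{\rm loc}(V)$. By Lemma \ref{dilation}, $(N^{-1}R\Pi)\circ\Theta_N\circ(N\Pi)\in\sS$, and \eqref{words} follows.

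\textbf{Step 2:} We create the zonal flow. Start from $\xi\in E$, and let $c=\tilde\xi_2\in\C$. The other blocks of $E$ take part in no boost and in no triad. They will only be multiplied by positive constants, so we do not follow them.

Apply $A_{n_0,1}$ and then $A_{2-2m,1}$. Now $\tilde v_2=c\cosh^21$, and $v_{n_0}$ and $v_{2-2m}$ are positive multiples of $c$. By \eqref{sym}, $v_{2m-2}$ is a negative multiple of $\bar c$. The indices $n_0$ and $2m-2$ exceed $m$ and differ by $\ell$. Run the corresponding flow $\Psi$ for a short time $\eta$. By \eqref{triad},
\[
z=-\eta\big(c_0\hat c^{\,2}+O(\eta)\big),\qquad v_{0,3m}=O(\eta),
\]
where $c_0>0$ is a constant, $\hat c=c$ if $m=3$, and $\hat c=\bar c$ if $m\geq5$. These estimates hold in $C^1_{\rm loc}$ with respect to $c$.

Take $\eta=e^{-\eps t}$ with $t$ large, and next apply $e^{t\eps\Delta}$. Put
\[
a_t=e^{-\eps\kappa_2t}\cosh^21,\qquad b_t=c_0\,e^{-\eps(1+\ell^2)t}.
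\]
Since $\kappa_2=\alpha^2+4$ and $\ell<\alpha$, we have $a_t/b_t\to0$. From now on we measure $v_2$ and all $v_n$ with $n>m$ in units of $a_t$, and all zonal coordinates in units of $b_t$. In these units, as $t\to\infty$, the state converges in $C^1_{\rm loc}$ to
\begin{equation}\label{state}
\tilde v_2=c,\qquad z=-\hat c^{\,2},\qquad v_n=0\ \ (n>m),\qquad v_{0,n}=0\ \ (0<n\neq\ell).
\end{equation}
Here we used that $\kappa_n>\kappa_2$ for $n>m$, and that $3m>\ell$.

The change of units does not affect the boosts. It turns $\Psi^{n,n'}_{\tau/b_t}$ into the time-$\tau$ map of the system \eqref{triad} in which the right sides of the two zonal equations are multiplied by $(a_t/b_t)^2$. So in the limit the zonal coordinates stay at the values \eqref{state}. In particular $z_+=0$, and the first column of \eqref{triad} becomes a linear rotation. The convergence is in $C^1_{\rm loc}$, by smooth dependence of ordinary differential equations on parameters. We describe the remaining maps in this limit.

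\textbf{Step 3:} We transport a copy of $c$ and bring it back. Apply $A_{n_0,\beta}$, with $\beta$ to be chosen. This gives $\tilde v_2=c\cosh\beta$ and $\tilde v_{n_0}=c\sinh\beta$. For $j=0,\dots,m-1$ in turn, apply $\Psi^{n_j,n_{j+1}}_{\tau_j/b_t}$ with
\[
\tau_j=\frac{\ell}{\alpha}\,(h_{n_j}h_{n_{j+1}})^{-1/2}.
\]
In the variables $p_j=h_{n_j}^{1/2}v_{n_j}$, the limit of this map is the time-one map of $\dot p_{j+1}=zp_j$, $\dot p_j=-\bar zp_{j+1}$. It starts from $p_{j+1}=0$. So the new value of $p_{j+1}$ is $\frac z{|z|}\sin|z|$ times the old value of $p_j$. Since $m$ is odd, after the $m$ steps we have
\[
\tilde v_{n_m}=-\gamma\,c\sinh\beta\,\Big(\frac{\hat c}{|c|}\Big)^{2m}\sin^m(|c|^2),\qquad
\gamma=\Big(\frac{d_{n_m}/h_{n_m}}{d_{n_0}/h_{n_0}}\Big)^{1/2}.
\]
The ratio $d_n/h_n=(\kappa_n-m^2)/(\kappa_n-\ell^2)$ is strictly increasing for $n>m$, because $\ell<m$. Hence $\gamma>1$. Finally apply $A_{n_m,\beta}$. The coordinate $\tilde v_2$ becomes
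\begin{equation}\label{Gamma}
\Gamma_2(c)=c\cosh^2\beta\,\bigg(1-\gamma\tanh^2\beta\,\Big(\frac{\hat c}{|c|}\Big)^{2m}\sin^m(|c|^2)\bigg),
\end{equation}
which is a smooth function of $c\in\C$.

\textbf{Step 4:} We find the zero. Let $\Theta_t$ be the composition of all the maps in Steps 2 and 3, at finite $t$. Let $R_t$ be the dilation that equals $a_t^{-1}$ on $\cH_{1,2}$ and $e^{\eps\kappa_nt}$ on every other block $\cH_{1,n}\subset E$. Then $R_t\Pi\Theta_t\to\Gamma$ in $C^1_{\rm loc}(E)$, where $\Gamma$ acts by $\Gamma_2$ on the coordinate $c$ and as the identity on the other blocks. By \eqref{words}, $\Gamma\circ\Pi\in\sS$.

Choose $\beta$ with $\gamma\tanh^2\beta>1$. There is $c_*\in(0,\sqrt{\pi/2})$ with $\gamma\tanh^2\beta\,\sin^m(c_*^2)=1$. In polar coordinates $c=\rho e^{i\phi}$, the last factor of \eqref{Gamma} is $1-\gamma\tanh^2\beta\;e^{\pm2im\phi}\sin^m(\rho^2)$. It vanishes at $c_*$. At this point its $\rho$-derivative is real and nonzero, and its $\phi$-derivative is imaginary and nonzero. So we may take for $\xi_*$ the point of $\cH_{1,2}$ with $c=c_*$.
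\end{proof}

\subsection{Homoclinic orbits}

\begin{proposition}\label{homoclinic}
Let $\eps\in(0,\eps_0)$, with $\eps_0$ as in Proposition \ref{hyp}. Then the set of $\omega$ over which $F$ has a nondegenerate homoclinic orbit is not a null set.
\end{proposition}

\begin{proof}
Call a continuous path $(-\infty,0]\to\cK$ a \emph{good past} if there is a $C^1$ map $\varphi$, from a neighbourhood of $0$ in $E$ to $\cH$, such that $\Pi\circ\varphi=\mathrm{id}$ and the image of $\varphi$ has the property in Proposition \ref{pesin}(iii). Call a continuous path $[0,\infty)\to\cK$ a \emph{good future} if there is a $C^1$ submanifold $W^s\ni0$ that has the property in Proposition \ref{pesin}(iv) and satisfies $\cH=E\oplus T_0W^s$. Each of these properties involves only the maps defined by the half-path in question. Let $\PP_-$ and $\PP_+$ be the laws of the two halves of $Z$. By Propositions \ref{pesin} and \ref{hyp}, $\PP_-$-almost every past and $\PP_+$-almost every future are good.

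\textbf{Step 1:} We connect a given good past to a given good future. Choose $N$ so large that $\xi_*/N$ is an interior point of the domain of $\varphi$. By Lemma \ref{dilation} and Proposition \ref{fold}, the map $v\mapsto\Gamma(N\Pi v)$ lies in $\sS$. So there are controls $\zeta_j$ such that $S_{\zeta_j}\circ\varphi\to\Gamma(N\,\cdot)$ in $C^1$ near $\xi_*/N$. Extend $\zeta_j$ by zero for a time $t_j\in[1,2]$, chosen so that its total length is an integer. Along a subsequence $t_j\to t$. For the extended controls we then have
\[
S_{\zeta_j}\circ\varphi\to S^0_t\circ\Gamma(N\,\cdot)\qquad\text{in }C^1\text{ near }\xi_*/N .
\]
The limit vanishes at $\xi_*/N$. Its derivative there is an isomorphism onto $E$, because $\mathrm{d}S^0_t(0)=e^{t\eps\Delta}$ preserves $E$. So the limit meets $W^s$ transversally, and such an intersection persists under $C^1$-small perturbations.

Recall that $S_\zeta(v)$ is smooth in $(\zeta,v)\in L^4\times\cH$. We obtain an integer $T$ and a nonempty open set $O\subset L^4([0,T];\cK)$ with the following property. For every $\zeta\in O$ there is $\xi\neq0$ at which $S_\zeta\circ\varphi$ meets $W^s$ transversally.

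Consider a continuous path that has the given past on $(-\infty,0]$, an element of $O$ on $[0,T]$, and the given future after time $T$. The orbit through $\varphi(\xi)\neq0$ is $O(e^{-\lambda|n|/2})$. A bounded solution of its variational equation is tangent to the image of $\varphi$ at time $0$, and to $W^s$ at time $T$. Since $\dim E=\operatorname{codim}W^s$, transversality forces it to vanish at time $0$. By injectivity of the derivatives it vanishes at all times. So the orbit is a nondegenerate homoclinic orbit.

\textbf{Step 2:} We show that the noise realizes these connections. Suppose that all paths with a nondegenerate homoclinic orbit lie in a Borel null set $\mathcal{N}$. Fix an integer $T\geq1$. The pair $(Z_0,Z_T)$ has a positive density. By the Markov property, the joint law of $Z|_{(-\infty,0]}$ and $Z_{T+\cdot}|_{[0,\infty)}$ is therefore equivalent to $\PP_-\otimes\PP_+$. Given these two half-paths, $Z|_{[0,T]}$ is an Ornstein--Uhlenbeck bridge. Since $e_1e_2\neq0$, the Cameron--Martin space of this bridge is $H^1_0([0,T];\cK)$, which is dense in $L^4$. So the bridge gives positive measure to every nonempty open subset of $L^4([0,T];\cK)$.

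By Fubini's theorem, for $\PP_-\otimes\PP_+$-almost every pair of half-paths and for all $T$, the corresponding section of $\mathcal{N}$ has bridge measure zero. Almost every pair is good, so this contradicts Step 1.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec5}

The noise repeats the event found in Section \ref{sec4} with positive frequency. At each repetition, an orbit may either stay close to the laminar solution or follow the homoclinic excursion. In this section we show that these choices can be made independently.

\subsection{The Birkhoff--Smale theorem for regular cocycles}

\begin{thm}\label{BS}
Let $0$ be a hyperbolic fixed point of a regular cocycle $F$ over $(\Omega,\mathscr{F},\PP,\theta)$. Assume that the set of $\omega$ with a nondegenerate homoclinic orbit is not a null set. Then there are $y_0\in\cH\setminus\{0\}$, a number $0<\rho\leq\|y_0\|/8$, and a set $G\in\mathscr{F}$ with $\PP(G)>0$, such that the following holds. Put $J(\omega)=\{j\in\Z:\theta^j\omega\in G\}$. There is a measurable family of topological embeddings $\pi_\omega\colon\{1,2\}^{J(\omega)}\to\cH$, defined almost surely, with $F_\omega\circ\pi_\omega=\pi_{\theta\omega}\circ\sigma$. Their images form a hyperbolic family, and for $\omega\in G$
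\[
\|\pi_\omega(s)\|\leq\rho\ \text{ if }s(0)=1,\qquad \|\pi_\omega(s)-y_0\|\leq\rho\ \text{ if }s(0)=2 .
\]
\end{thm}

\begin{proof}
All operator norms in this proof refer to the norms of Proposition \ref{pesin}.

\textbf{Step 1:} We select one approximate homoclinic orbit. By Proposition \ref{pesin}(i),(ii), the operator $\mathcal{T}_\omega(0)$ is invertible on $X_\omega$. Its inverse is given by two geometric series and has norm at most $(1-e^{-\lambda})^{-1}$. If $|v_n|_{\theta^n\omega}\to0$ as $|n|\to\infty$, then $\mathcal{T}_\omega(v)-\mathcal{T}_\omega(0)$ is compact, so $\mathcal{T}_\omega(v)$ is Fredholm of index zero. This applies to a nondegenerate homoclinic orbit $v$. In that case $\mathcal{T}_\omega(v)$ is injective, and hence invertible. Also $v_0\neq0$, because the maps $F_\omega$ are injective.

Let $\mathcal{Y}$ be the countable set of finitely supported sequences whose nonzero entries lie in a fixed countable dense subset of $\cH$. Let $y\in\mathcal{Y}$, and let $M\geq C_0+(1-e^{-\lambda})^{-1}$ be an integer. Define $G(y,M)$ as the set of $\omega$ such that
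\begin{enumerate}[(1)]
\item $\|y_0\|\geq1/M$ and $|y|_\omega\leq M$;
\item $\mathrm{d}F_{\theta^n\omega}(w)$ and $\mathrm{d}^2F_{\theta^n\omega}(w)$ have norm at most $M$ whenever $n\in\Z$ and $|w-y_n|_{\theta^n\omega}\leq1/2$;
\item $|\xi|_\omega\leq M|\mathcal{T}_\omega(y)\xi|_\omega$ for all finitely supported $\xi$;
\item $|\mathcal{F}_\omega(y)|_\omega\leq1/(32M^3)$.
\end{enumerate}
By separability this set is measurable. Suppose that $v$ is a nondegenerate homoclinic orbit over $\omega$. For large $M$, conditions (1)--(3) hold for $v$ with $M/2$ in place of $M$, and with radius $3/4$ in (2). Then $\omega\in G(y,M)$ for every $y\in\mathcal{Y}$ close enough to $v$ in $X_\omega$. So one of the countably many sets $G(y,M)$ has positive measure. Fix it, and let $y$ be supported in $[-N,N]$. Since $\theta$ is aperiodic, there is $G\subset G(y,M)$ of positive measure such that distinct elements of $J(\omega)$ differ by more than $2N+4M+2$.

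\textbf{Step 2:} We glue translates of $y$. For $s\in\{1,2\}^{J(\omega)}$ put
\[
y^s_n=\sum_{j\in J(\omega),\ s(j)=2}y_{n-j},\qquad \mathcal{T}=\mathcal{T}_\omega(y^s).
\]
The translates have well separated supports, and $F_\omega(0)=0$. So $y^s\in X_\omega$, and $y^s$ satisfies (2) and (4).

Let $\xi\in X_\omega$ and $n_0\in\Z$, and put $\chi_n=\max\{0,1-|n-n_0|/(2M)\}$. Then
\[
(\mathcal{T}(\chi\xi))_n=\chi_{n-1}(\mathcal{T}\xi)_n+(\chi_n-\chi_{n-1})\xi_n .
\]
The support of $\chi$ meets at most one translate of $[-N,N]$ by an element of $J(\omega)$. So we can apply to $\chi\xi$ either (3), at the corresponding point of $G$, or the bound for $\mathcal{T}_\omega(0)^{-1}$. Omitting the indices of the norms, we get
\begin{equation}\label{local}
|\xi_{n_0}|\leq\max_{|n-n_0|\leq2M}\Big(M|(\mathcal{T}\xi)_n|+\tfrac12|\xi_n|\Big).
\end{equation}
Hence $|\xi|_\omega\leq2M|\mathcal{T}\xi|_\omega$. If $s$ takes the value $2$ only finitely often, then $\mathcal{T}$ has index zero and is therefore onto. For general $s$, we solve the equation for truncations of $s$ and take a weak limit in each coordinate. Thus $\mathcal{T}$ is always invertible, and its inverse has norm at most $2M$.

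\textbf{Step 3:} We correct $y^s$ to an orbit. Let $\rho=1/(8M^2)$, so that $\rho\leq\|y_0\|/8$. Consider $v\mapsto v-\mathcal{T}^{-1}\mathcal{F}_\omega(v)$ on the closed ball of radius $\rho$ about $y^s$ in $X_\omega$. By (2), its Lipschitz constant is at most $2M^2\rho=1/4$. By (4), it moves the center by at most $\rho/2$. So the ball contains exactly one orbit $v^{\omega,s}$. Moreover $\mathcal{T}_\omega(v^{\omega,s})$ has an inverse of norm at most $4M$, which is the required hyperbolicity.

Put $\pi_\omega(s)=v^{\omega,s}_0$. The two inequalities in the statement are clear. Uniqueness gives $F_\omega\circ\pi_\omega=\pi_{\theta\omega}\circ\sigma$. Regard $s$ as the restriction of an element of $\{1,2\}^\Z$. Then the map $(\omega,s)\mapsto v^{\omega,s}\in\cH^\Z$ has a Borel graph, so it is measurable.

If $s(j)\neq s'(j)$, then the two orbits differ at time $j$. Since the maps $F_\omega$ are injective, they differ at time $0$. So $\pi_\omega$ is injective.

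Finally, suppose that $s$ and $s'$ agree on $J(\omega)\cap[-L,L]$, and put $\xi=v^{\omega,s}-v^{\omega,s'}$. For $|n|<L-N$ we have $|\xi_n|\leq2\rho$, and (2) gives $|(\mathcal{T}\xi)_n|\leq M\rho|\xi_{n-1}|$. For $|n_0|<L-N-2M$, inequality \eqref{local} therefore yields
\[
|\xi_{n_0}|\leq\tfrac58\max_{|n-n_0|\leq2M+1}|\xi_n| .
\]
Iterating, we see that $|\xi_0|$ is exponentially small in $L$. So $\pi_\omega$ is continuous. Its domain is compact, so it is an embedding.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
By Section \ref{sec2} we may assume that $\bk=(0,m)$. Let $\eps_0$ be given by Proposition \ref{hyp}, and let $\eps\in(0,\eps_0)$. By Propositions \ref{hyp} and \ref{homoclinic}, Theorem \ref{BS} applies to the cocycle $F$ of \eqref{conj}. Denote the resulting objects by $y_0$, $\rho$, $G'$, $J'$ and $\pi'_\omega$. Choose $\zeta_*\in\cK$ such that
\[
G=G'\cap\{\omega:\|Z_0(\omega)-\zeta_*\|\leq\rho\}
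\]
has positive measure. Let $U_1$ and $U_2$ be the closed balls of $L^2_0$ with radius $2\rho$ and centers $\zeta_*$ and $\zeta_*+y_0$. They are disjoint, because $4\rho<\|y_0\|$.

Extend each $s\in\{1,2\}^{J(\omega)}$ to $s'\in\{1,2\}^{J'(\omega)}$ by the value $1$, and set
\[
\pi_\omega(s)=Z_0(\omega)+\pi'_\omega(s').
\]
Properties (a) and (c) follow from Theorem \ref{BS} and \eqref{conj}, with the invariant subspace $\cH$. If $j\in J(\omega)$ and $j\geq0$, then $\theta^j\omega\in G$, and hence
\[
\Phi^j_\omega(\pi_\omega(s))=Z_0(\theta^j\omega)+\pi'_{\theta^j\omega}(\sigma^js')\in U_{s(j)} .
\]
This is (b), and the proof of Theorem \ref{main} is complete. \qed

\end{document}
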